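\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HZ}{H\underline{\Z}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\MUG}{MU^{((G))}}
\newcommand{\BPG}{BP^{((G))}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
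\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}

\title{$C_{2^n}$-equivariant Lubin--Tate theory is Gross--Hopkins self-dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Extending results known for the group $C_2$ and for heights at most two, we determine the Gross--Hopkins duals of the higher real $K$-theories at the prime $2$, for all heights and all finite groups of automorphisms with nontrivial cyclic Sylow $2$-subgroups. The dual is a suspension by an explicit virtual representation. We deduce this from Gorenstein duality for the Hill--Hopkins--Ravenel spectra $BP^{((C_{2^n}))}\langle m\rangle$, which in turn follows from the Anderson self-duality of $H\underline{\Z}$.
\end{abstract}

\maketitle
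\tableofcontents

\section{Introduction}

We show that Lubin--Tate theory $E$ at the prime $2$, with an action of $G=C_{2^n}$, is its own Gross--Hopkins dual up to an $RO(G)$-graded shift, and we find the shift. This determines the dual of the higher real $K$-theory $E^{hG}$ at every height. Our approach comes from Hogle, May and Zou \cite{HMZ}. They combine the Anderson self-duality of equivariant Eilenberg--MacLane spectra with the tensor-hom adjunction, and obtain self-injectivity of rings that they never compute. We feed the same self-duality and the same adjunction into modules over the norms of Real bordism. We do not need the homotopy groups of $E^{hG}$, or any differential in the spectral sequences converging to them.

Gross--Hopkins duality \cite{HG} is the $K(h)$-local form of Brown--Comenetz duality. Its dualizing object is known algebraically, but at small primes this description holds only up to an exotic invertible spectrum. For that reason the formula for Spanier--Whitehead duals in \cite{BGHS} does not determine the Gross--Hopkins duals of higher real $K$-theories, and these have been found one family at a time. At odd primes, height $p-1$ is treated in \cite{BBS}. At the prime $2$, heights one and two are governed by duality for $ko$ and $tmf$ \cite{MR,BGR}. For the group $C_2$, all heights are treated by Heard, Li and Shi \cite{HLS}, and the connective version is due to Greenlees and Meier \cite{GM}. We know of no computation above height two for a group with an element of order four. Among the missing cases is the action of $C_8$ at height four, which is closely tied to the Kervaire invariant problem \cite{HHR}.

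We first prove a connective statement. Let $\lambda$ be the plane on which a generator of $G$ rotates by $2\pi/2^n$. Write the regular representation as $\rho_G=\rho_++\rho_-$, where $C_2$ acts on $\rho_\pm$ by $\pm1$. The underlying homotopy of $\MUG$ is polynomial on orbits $G\cdot r_i$ with $|r_i|=2i$.

\begin{mainthm}[cf.\ Theorem \ref{thm:gorenstein}]\label{thm:A}
Let $G=C_{2^n}$, let $S$ be a finite set of positive integers, and let $R_S=\MUG/(G\cdot\bar r_i : i\notin S)$. The Anderson dual of $R_S$ is
\[
I_\Z R_S\simeq\Sigma^{W_S}\Gamma_SR_S,\qquad W_S=2-\lambda+\sum_{i\in S}(i\rho_G+\rho_+),
\]
as a genuine $G$-equivariant $\MUG$-module. Here $\Gamma_S$ is local cohomology at the remaining generators.
\end{mainthm}

The case $S=\{1,3,\dots,2^m-1\}$ is Gorenstein duality for $\BPG\langle m\rangle$. Localizing it at a $G$-fixed point of height $2^{n-1}m$ leads to the main result.

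\begin{mainthm}[cf.\ Theorem \ref{thm:main}]\label{thm:B}
Let $E$ be the Lubin--Tate theory of a formal group $\cF$ of height $h$ over a finite field $k$ of characteristic $2$. Let $\tG\subseteq\Aut_k(\cF)$ be a finite group with Sylow $2$-subgroup $G=C_{2^n}$, $n\geq1$, and write $h=2^{n-1}m$. Put
\[
V=2-\lambda-m\rho_-,
\]
inflated to $\tG$ along the retraction $\tG\to G$. Then $I_hE\simeq\Sigma^VE$ as $E$-modules with $\tG$-action, and
\[
I_h(E^{h\tG})\simeq(\Sigma^VE)^{h\tG}.
\]
\end{mainthm}

Finite $2$-subgroups of $\Aut(\cF)$ are cyclic unless $h\equiv2\pmod4$ \cite{Hewett}. At all other heights, Theorem \ref{thm:B} therefore covers every finite subgroup of even order. We do not treat groups containing $Q_8$, or odd primes.

The duality also produces self-injective rings at every height.

\begin{mainthm}[cf.\ Theorem \ref{thm:selfinj}]
With $E$ and $\tG$ as above, let $Z$ be a finite spectrum of type $h$. The $RO(\tG)$-graded homotopy ring of $(E\wedge\End Z)^{h\tG}$ is self-injective.
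\end{mainthm}

\subsection{Acknowledgments}
Besides the strategy of \cite{HMZ}, several ideas are borrowed. The self-duality of $\HZ$ for cyclic $2$-groups is due to Zeng \cite{Zeng}, and the groups for which $\HZ$ is self-dual are classified in \cite{KKLSX}. The module $J$ of Section \ref{sec:anderson} is a normed version of the module $BP\mathbb{R}/\bar v^\infty$ of Greenlees and Meier \cite{GM}, and we follow them in passing from it to the truncated spectra. The use of a connective model to find a Gross--Hopkins dual goes back to Mahowald and Rezk \cite{MR}. The model of $E$ that we use is that of Beaudry, Hill, Shi and Zeng \cite{BHSZ}.

\subsection{Organization}
Section \ref{sec:prelim} states the results we cite on norms, Borel spectra and Lubin--Tate theory. Section \ref{sec:anderson} computes the Anderson duals of $\MUG$ and its quotients. Section \ref{sec:GH} compares these with Lubin--Tate theory and proves Theorem \ref{thm:B}. Section \ref{sec:selfinj} treats self-injectivity.

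\subsection{Notation}
Everything is localized at $2$, so $\Z$ means $\Z_{(2)}$. We fix $G=C_{2^n}=\langle\gamma\rangle$ with $n\geq1$, and $\N=\{1,2,\dots\}$. The regular representation of $C_2$ is $\rho_2=1+\sigma$. Thus $\rho_+=\Ind_{C_2}^G1$ and $\rho_-=\Ind_{C_2}^G\sigma$. We write $G\cdot x$ for the list $x,\gamma x,\dots,\gamma^{2^{n-1}-1}x$. A genuine $G$-spectrum is \emph{$t$-truncated} if its homotopy Mackey functors $\upi_j$ vanish for $j>t$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Norms and quotients of Real bordism}
Let $A=\MUG=N_{C_2}^GMU_{\mathbb R}$. This is a connective commutative $G$-ring spectrum, and we write $A_*$ for its underlying homotopy ring. For a $C_2$-equivariant $A$-module $X$, the relative norm is the $G$-equivariant $A$-module
\[
\Nm X=A\wedge_{N_{C_2}^GA}N_{C_2}^GX.
\]
We use the following standard properties; see \cite[\S2 and Appendices A, B]{HHR}.
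\begin{enumerate}
\item[(N1)] The functor $\Nm$ is symmetric monoidal and preserves filtered colimits. For $U\in RO(C_2)$ we have $\Nm\Sigma^UX\simeq\Sigma^{\Ind U}\Nm X$.
\item[(N2)] An exhaustive filtration $X_0\to X_1\to\cdots$ of $X$ induces an exhaustive filtration of $\Nm X$ by total degree, and $\gr\Nm X\simeq\Nm\gr X$.
\item[(N3)] The norm of a wedge $\bigvee_aS^{U_a}$ has one summand for each orbit of functions $f$ from $G/C_2$ to the index set. If $f$ has stabilizer $H$, this summand is $G_+\wedge_HS^{U_f}$ with $U_f=\sum_{x\in G/H}\Ind_{C_2}^HU_{f(x)}$.
\end{enumerate}
An infinite smash product of modules with units means the colimit of the finite smash products along the units. Given classes $\bar r_i\in\pi^{C_2}_{i\rho_2}A$ and a subset $T\subseteq\N$, put
\[
Q_T=\Nm\Big(\bigwedge_{i\in T}A/\bar r_i\Big),
\]
with smash products taken over $A$. This is the quotient $A/(G\cdot\bar r_i:i\in T)$ of \cite[\S2.4]{HHR}.

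\begin{thm}[{\cite[\S\S5.4, 6.1, 6.2]{HHR}}]\label{thm:HHR}
Every element of $A_{2i}$ lifts to $\pi^{C_2}_{i\rho_2}A$. There are $r_i\in A_{2i}$ with $A_*=\Z[G\cdot r_1,G\cdot r_2,\dots]$. For any such generators and any lifts $\bar r_i$, there is an equivalence $Q_\N\simeq\HZ$.
\end{thm}

Fix such classes $\bar r_i$. The module $Q_\N$ detects the top homotopy of a truncated module.

\begin{lem}\label{lem:top}
If $Y$ is a $t$-truncated $A$-module, then the unit $A\to Q_\N$ induces an isomorphism $\upi_tF_A(Q_\N,Y)\cong\upi_tY$.
\end{lem}

\begin{proof}
Filter $A/\bar r_i$ with quotients $A$ and $\Sigma^{i\rho_2+1}A$. By (N2) and (N3), the cofiber $Q_\N/A$ is built from modules $A\wedge G_+\wedge_HS^U$ in which $U$ contains some $\Ind_{C_2}^H(i\rho_2+1)$. Since $\dim U^H\geq2$, the spectrum $F_A(Q_\N/A,Y)$ is $(t-2)$-truncated.
\end{proof}

\subsection{Borel spectra and local cohomology}
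A \emph{Borel} spectrum is a spectrum with a group action, with equivalences detected on underlying spectra. Every genuine $G$-spectrum has an underlying Borel spectrum.

Let $B$ be an $E_\infty$-ring with $G$-action, and let $\fa\subseteq\pi_*B$ be a finitely generated homogeneous $G$-stable ideal. The local cohomology functor $\Gamma_\fa$ of \cite{GMay} is the coreflection onto modules whose homotopy is $\fa$-power torsion. This subcategory is $G$-stable, so $\Gamma_\fa$ lifts to Borel $B$-modules. An equivariant module map $X'\to X$ identifies $X'$ with $\Gamma_\fa X$ as soon as it does so on underlying modules. The same remarks apply to localization at a $G$-stable multiplicative set. If $\fa$ is generated by a sequence of length $d$ that is regular on $\pi_*X$, then $\pi_*\Gamma_\fa X\cong\Sigma^{-d}H^d_\fa(\pi_*X)$.

\begin{defn}
Let $X$ be a Borel $G$-spectrum. An element $s\in\pi_0X$ \emph{survives} if its image in $\pi_0(X_{hG})$ is nonzero.
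\end{defn}

If $f$ is an equivariant map and $f(s)$ survives, then $s$ survives. The converse holds when $f$ has an equivariant retraction.

\subsection{Lubin--Tate theory}
Let $\cF$ be a formal group of height $h$ over a perfect field $k$ of characteristic $2$. The Lubin--Tate theory $E=E(k,\cF)$ is an $E_\infty$-ring depending functorially on the pair $(k,\cF)$ \cite{GH}. The maximal homogeneous ideal of $E_*$ is generated by a regular sequence,
\[
\fm=(v_0,\dots,v_{h-1}),\qquad v_0=2.
\]
Let $M_hX$ be the fiber of $L_hX\to L_{h-1}X$. The \emph{Gross--Hopkins dual} of $X$ is
\[
I_hX=F(M_hX,I_{\Q/\Z}),
\]
where $I_{\Q/\Z}$ is the Brown--Comenetz dual of the sphere. We need the following facts.
\begin{enumerate}
\item[(E1)] The functor $M_h$ preserves colimits and inverts $K(h)$-equivalences. We have $M_hE\simeq\Gamma_\fm E$, so $\pi_*M_hE\cong\Sigma^{-h}H^h_\fm(E_*)$. A map of $E$-modules is a $K(h)$-equivalence if and only if it is an equivalence modulo $v_0,\dots,v_{h-1}$ \cite{HSt}.
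\item[(E2)] The Tate construction of a $K(h)$-local spectrum with an action of a finite group is $K(h)$-acyclic \cite{HSa}.
\item[(E3)] If $k$ is finite, $E_0E/\fm$ is a union of finite \'etale $\F_2$-algebras, by Lazard's theorem on isomorphisms of formal groups; see \cite{Rezk}.
\item[(E4)] If $G\subseteq\Aut_k(\cF)$, there is an equivariant map $\Delta\colon S^{\rho_G}\to E$ whose underlying class is a unit. It is the norm of a $C_2$-equivariant unit $S^{\rho_2}\to E$, which exists by \cite{HaSh}.
\end{enumerate}
The \emph{socle} of an $E_*$-module is the submodule killed by $\fm$.

The Quillen idempotent exhibits $\pi^e_*\BPG=\Z[G\cdot t_1,G\cdot t_2,\dots]$ as a $G$-equivariant ring retract of $A_*$. Here $|t_j|=2(2^j-1)$, and the $t_j$ are the generators used in \cite{BHSZ}. For $m\geq1$ let
\[
P=\Z[G\cdot t_1,\dots,G\cdot t_m],
\]
regarded as the quotient of this retract by the orbits of the $t_j$ with $j>m$.

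\begin{thm}[\cite{BHSZ}]\label{thm:BHSZ}
There is a formal group $\cF$ of height $h=2^{n-1}m$ over $\F_2$, with $G\subseteq\Aut(\cF)$, whose Lubin--Tate theory has
\[
E_*=\Z_2[G\cdot t_1,\dots,G\cdot t_{m-1},G\cdot u^{\pm1}]^\wedge_\fm,\qquad
\fm=\big(G\cdot t_1,\dots,G\cdot t_{m-1},G\cdot(u-\gamma u)\big),
\]
where $|u|=2$. There is an equivariant map of homotopy ring spectra $A\to E$. On homotopy it is the composite of $A_*\to P$ with the equivariant map $\varphi\colon P\to E_*$ given by $t_j\mapsto t_j$ for $j<m$ and $t_m\mapsto u^{2^m-1}$.
\end{thm}

We call this $E$ the \emph{standard model}.

\section{Equivariant Anderson duality}\label{sec:anderson}

In this section spectra are genuine. The Anderson dual $I_\Z X=F(X,I_\Z)$ of a $G$-spectrum has short exact sequences
\begin{equation}\label{eq:ses}
0\to\Ext(\upi_{-j-1}X,\Z)\to\upi_jI_\Z X\to\Hom(\upi_{-j}X,\Z)\to0,
\end{equation}
where dualizing a Mackey functor exchanges restrictions and transfers. For an $A$-module $X$, the tensor-hom adjunction gives
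\begin{equation}\label{eq:adj}
F_A(X,I_\Z A)\simeq I_\Z X.
\end{equation}
It is therefore enough to identify $I_\Z A$. The starting point is the following.

\begin{prop}[{\cite{Zeng}, \cite[\S4.2]{HMZ}}]\label{prop:seed}
There is an equivalence $\Sigma^{\lambda-2}I_\Z\HZ\simeq\HZ$.
\end{prop}

\subsection{The dual of $\MUG$}
We begin with $C_2$-equivariant modules. Let $\Gamma_i$ be the fiber of $A\to A[\bar r_i^{-1}]$, and put $J_i=\Sigma^{i\rho_2+1}\Gamma_i$. Since $\Gamma_i/\bar r_i\simeq A/\bar r_i$, we have
\begin{equation}\label{eq:one}
F_A(A/\bar r_i,J_i)\simeq\Sigma^{-i\rho_2-1}J_i/\bar r_i\simeq A/\bar r_i.
\end{equation}
As $J_i[\bar r_i^{-1}]=0$, the module $J_i$ is the colimit of the modules $F_A(A/\bar r_i^{\,a+1},J_i)$ for $a\geq0$. Place the $a$th of these in filtration $ai$. By \eqref{eq:one},
\begin{equation}\label{eq:grJ}
\gr J_i\simeq A/\bar r_i\wedge\bigvee_{a\geq0}S^{-ai\rho_2}.
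\end{equation}
The bottom stage is a map $\iota_i\colon A/\bar r_i\to J_i$, which also provides $J_i$ with a unit. For $T\subseteq\N$ with complement $T^c$, define
\[
J_T=\Nm\Big(\bigwedge_{i\in T}J_i\Big),\qquad X_T=Q_T\wedge_AJ_{T^c},\qquad J=J_\N.
\]
Thus $X_\N\simeq\HZ$ and $X_\emptyset=J$. The maps $\iota_i$ induce maps $X_T\to X_{T'}$ for $T'\subseteq T$.

\begin{lem}\label{lem:filt}
Let $T\subseteq\N$.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item The module $X_T$ has an exhaustive filtration with $\gr_0=\HZ$. For $d>0$, the quotient $\gr_d$ is $F(C_d,\HZ)$, where $C_d$ is a finite wedge of cells $G_+\wedge_HS^{c\rho_H}$ with $c|H|=2d$.
\item The module $X_T$ is $0$-truncated, and $\HZ\to X_T$ is an isomorphism on $\upi_0$.
\item If $T'\subseteq T$ and every element of $T\setminus T'$ is at least $d$, then the cofiber of $X_T\to X_{T'}$ is $(-2d/|G|)$-truncated.
\end{enumerate}
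\end{lem}

\begin{proof}
By (N2), \eqref{eq:grJ} and Theorem \ref{thm:HHR},
\[
\gr X_T\simeq\HZ\wedge N_{C_2}^G\Big(\bigvee_{(a_i)}S^{-(\sum ia_i)\rho_2}\Big),
\]
where $(a_i)$ runs over the finitely supported sequences of nonnegative integers indexed by $T^c$. Now (N3) gives (a).

The sphere $S^{c\rho_H}$ has reduced cells only in dimensions at least $c$, and $c\geq2d/|G|$. Hence $\gr_d$ is $(-2d/|G|)$-truncated, which gives (b). On associated graded objects, $X_T\to X_{T'}$ is the inclusion of a wedge summand, and the remaining summands have degree at least $d$. This gives (c).
\end{proof}

\begin{prop}\label{prop:hom}
For every $T\subseteq\N$, there is an equivalence $X_T\simeq F_A(Q_T,J)$ of $A$-modules.
\end{prop}

\begin{proof}
The equivalence \eqref{eq:one} is adjoint to a pairing $A/\bar r_i\wedge_AA/\bar r_i\to J_i$. Restricted along the unit of the second factor, this pairing is $\iota_i$. In particular it respects units. Smashing over $i\in T$ and applying $\Nm$ gives a pairing $Q_T\wedge_AQ_T\to J_T$, and hence a map
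\[
\beta_T\colon X_T\to F_A(Q_T,J).
\]
If $T$ is finite, then $\beta_T$ is an equivalence. Indeed each $A/\bar r_i$ is dualizable, \eqref{eq:one} is an equivalence, and $\Nm$ is symmetric monoidal.

In general, let $T_d=T\cap[1,d)$. Then $F_A(Q_T,J)=\lim_dF_A(Q_{T_d},J)$. The $d$th component of $\beta_T$ is the map $X_T\to X_{T_d}$ followed by the equivalence $\beta_{T_d}$. By Lemma \ref{lem:filt}(c), its cofiber has no homotopy above degree $-2d/|G|$. The limit of these cofibers is therefore zero.
\end{proof}

Self-duality of $\HZ$ enters twice in the next proof: once to construct a map, and once to show that it is an equivalence.

\begin{thm}\label{thm:dualA}
There is an equivalence of $A$-modules $J\simeq\Sigma^{\lambda-2}I_\Z A$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:seed}, the maps $\HZ\to\Sigma^{\lambda-2}I_\Z$ form the Mackey functor $\underline\Z$. Let $\tau_0$ be a generator at $G/G$. Restrictions in $\underline\Z$ are isomorphisms, so $\tau_0$ is an isomorphism on $\pi_0^e$.

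We extend $\tau_0$ up the filtration of $J$ in Lemma \ref{lem:filt}(a). The obstruction at stage $d$ lies in
\[
[\Sigma^{-1}F(C_d,\HZ),\Sigma^{\lambda-2}I_\Z]^G\cong\pi_{-1}^G(C_d\wedge\Sigma^{\lambda-2}I_\Z\HZ)\cong\pi^G_{-1}(C_d\wedge\HZ).
\]
This group vanishes because $C_d$ is connective. We obtain a map $J\to\Sigma^{\lambda-2}I_\Z$, which is adjoint to an $A$-module map
\[
\tau\colon J\to\Sigma^{\lambda-2}I_\Z A.
\]
By Lemma \ref{lem:filt}(b), $\tau$ is an isomorphism on $\pi_0^e$ and its source is $0$-truncated. Its target is also $0$-truncated, by \eqref{eq:ses}, since $A$ is connective and $S^{\lambda-2}$ has no cells of positive dimension.

Apply $F_A(Q_\N,-)$ to $\tau$. The source becomes $\HZ$ by Proposition \ref{prop:hom}. The target becomes $\HZ$ by \eqref{eq:adj} and Proposition \ref{prop:seed}. By Lemma \ref{lem:top}, the resulting self-map of $\HZ$ is an isomorphism on $\pi_0^e$. An endomorphism of $\underline\Z$ is multiplication by a scalar, so this self-map is an equivalence.

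The fiber $Y$ of $\tau$ is thus $0$-truncated with $F_A(Q_\N,Y)=0$. By Lemma \ref{lem:top}, $Y$ has no highest nonzero homotopy Mackey functor. Hence $Y=0$.
\end{proof}

\subsection{The duals of the quotients}
For a finite set $S\subset\N$, put
\[
R_S=Q_{S^c},\qquad\Gamma_SX=X\wedge_A\Nm\Big(\bigwedge_{i\in S}\Gamma_i\Big).
\]
The underlying homotopy of $R_S$ is $\Z[G\cdot r_i:i\in S]$. On underlying modules, $\Gamma_SX\to X$ is local cohomology at the ideal $(G\cdot r_i:i\in S)$.

\begin{thm}\label{thm:gorenstein}
Let $W_S=2-\lambda+\sum_{i\in S}(i\rho_G+\rho_+)$. Then $I_\Z R_S\simeq\Sigma^{W_S}\Gamma_SR_S$ as $A$-modules.
\end{thm}

\begin{proof}
By \eqref{eq:adj}, Theorem \ref{thm:dualA} and Proposition \ref{prop:hom},
\[
\Sigma^{\lambda-2}I_\Z R_S\simeq F_A(Q_{S^c},J)\simeq R_S\wedge_AJ_S.
\]
By (N1), the last module is the suspension of $\Gamma_SR_S$ by
$\sum_{i\in S}\Ind_{C_2}^G(i\rho_2+1)=\sum_{i\in S}(i\rho_G+\rho_+)$.
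\end{proof}

\begin{rem}
For $G=C_2$ and $S=\{1,3,\dots,2^m-1\}$, the shift is $(2^{m+1}-m-2)\rho_2+m+2-2\sigma$. This is the shift found in \cite{GM} for $BP\mathbb R\langle m\rangle$.
\end{rem}

Only the following consequence is needed in the next section.

\begin{cor}\label{cor:survive}
The underlying group $\pi_0(\Sigma^{W_S}\Gamma_SR_S/2^\infty)$ is $\Q/\Z$, and each of its nonzero elements survives.
\end{cor}

\begin{proof}
Put $X=\Sigma^{W_S}\Gamma_SR_S\simeq I_\Z R_S$. Its underlying homotopy is torsion-free with $\pi^e_0X=\Z$, which gives the first claim.

Since $R_S$ is connective, $\upi_0X=\Hom(\upi_0R_S,\Z)$. The restriction $\pi_0^GR_S\to\pi_0^eR_S=\Z$ is split by the unit. Dually, the transfer $\pi_0^eX\to\pi_0^GX$ is split injective. The composite
\[
\pi_0^e(X/2^\infty)=\pi_0^eX\otimes\Q/\Z\to\pi_0^GX\otimes\Q/\Z\hookrightarrow\pi_0^G(X/2^\infty)
\]
is therefore injective. It is the transfer for $X/2^\infty$, and so it factors through $\pi_0$ of the homotopy orbits.
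\end{proof}

\section{Gross--Hopkins duality}\label{sec:GH}

From now on all spectra are Borel. We first reduce self-duality to the survival of a single class.

\begin{lem}\label{lem:criterion}
Let $k$ be finite, let $\tG\subseteq\Aut_k(\cF)$ be a finite group, and let $U\in RO(\tG)$. If a socle element of $\pi_0\Sigma^UM_hE$ survives, then $I_hE\simeq\Sigma^UE$ as $E$-modules with $\tG$-action.
\end{lem}

\begin{proof}
Choose a character of $\pi_0(\Sigma^UM_hE)_{h\tG}$ that is nonzero on the given element. It defines a map $(\Sigma^UM_hE)_{h\tG}\to I_{\Q/\Z}$, which is the same as an equivariant map $\theta\colon S^U\to I_hE$.

By (E1) and Matlis duality, $\pi_*I_hE=\Hom(\pi_{-*}M_hE,\Q/\Z)$ is free of rank one over $E_*$. Its submodule $\fm\pi_*I_hE$ consists of characters that vanish on the socle. So $\theta$ is a generator, and its $E$-linear extension $\Sigma^UE\to I_hE$ is an equivalence.
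\end{proof}

\subsection{Comparison with the standard model}
In this subsection $E$ is the standard model of height $h=2^{n-1}m$, and $S=\{1,3,\dots,2^m-1\}$.

We choose the generators $r_i$ as follows. In degree $2(2^j-1)$, the inclusion $\pi_*^e\BPG\to A_*$ induces on indecomposables a split injection between free modules of rank $2^{n-1}$. It is therefore an isomorphism there, and we may take $r_{2^j-1}=t_j$. For any other $i$, the Quillen idempotent sends $r_i$ to a decomposable element, which we subtract from $r_i$. With these choices $R=R_S$ is a form of $\BPG\langle m\rangle$, and $\pi_*R=P$ as an $A_*$-module.

Let $y_1,\dots,y_h\in A_*$ be the elements
\[
2,\qquad G\cdot t_j\quad(1\leq j<m),\qquad\gamma^at_m-t_m\quad(0<a<2^{n-1}).
\]
They generate a $G$-stable ideal of $A_*$. We write $\fp$ both for this ideal and for its image in $P$. The $y_i$ form a regular sequence in $P$, and $P/\fp=\F_2[t_m]$.

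Since $2^m-1$ is odd, $\varphi(\gamma^at_m-t_m)$ is a unit multiple of $\gamma^au-u$. So the $\varphi(y_i)$ form a minimal set of generators of $\fm$, and $\fp=\varphi^{-1}(\fm)$. The elements $v_0,\dots,v_{h-1}\in\fp$ also map to a basis of $\fm/\fm^2$. Hence they form a regular system of parameters in the homogeneous localization $P_\fp$.

Theorem \ref{thm:BHSZ} provides only a map of homotopy rings $A\to E$. We need a coherent module structure, together with a map from $R$.

\begin{prop}\label{prop:module}
There are a Borel $E\wedge A$-module $\cE$, an equivariant $E$-linear equivalence $E\simeq\cE$, and an equivariant $A$-linear map $j\colon R\to\cE$. The ring $A_*$ acts on $\pi_*\cE\cong E_*$ through $\varphi$, and $\pi_*j=\varphi$.
\end{prop}

\begin{proof}
Give $E\wedge A$ the diagonal action. The map $A\to E$ induces an equivariant ring homomorphism $\mu\colon E_*A\to E_*$, so the prime ideal $\fq=\mu^{-1}(\fm)$ is $G$-stable. Define
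\[
\cE=L_{K(h)}(E\wedge R)_\fq,
\]
and let $j$ be the natural map. The unit of $R$ gives an equivariant $E$-linear map $E\to(E\wedge R)_\fq$. We claim that it is a $K(h)$-equivalence.

By Landweber exactness, $C=E_*R$ is the ring $E_*MU\otimes_{MU_*}P$. It is flat over $P$, and $C\otimes_PE_*=E_*E$. The homomorphism $\mu$ factors through $C$ and extends to $C_\fq$. The two images of $v_i$ in $C$, from $E_*$ and from $P$, agree modulo $v_0,\dots,v_{i-1}$. Since $C_\fq$ is flat over $P_\fp$, the sequence $v_0,\dots,v_{h-1}$ is regular on $C_\fq$, and $\fm C_\fq=\fp C_\fq$.

It follows that $C_\fq/\fm$ is a localization of $C\otimes_P\F_2[t_m^{\pm1}]$. This ring embeds in $C\otimes_P\F_2[u^{\pm1}]=E_*E/\fm$. By (E3), each of its elements $z$ of degree zero satisfies $z^{2^N}=z$ for some $N\geq1$. The localization of a ring with this property at a prime is a field. So the degree zero part of $C_\fq/\fm$ is a field, and $\mu$ identifies it with $\F_2$. By periodicity, $E_*/\fm\to C_\fq/\fm$ is an isomorphism. The claim follows from (E1), and hence $E\simeq\cE$.

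Finally, $C_\fq=E_*\oplus\ker\mu$, and the isomorphism modulo $\fm$ shows that $\ker\mu=\fm\ker\mu$. By Nakayama's lemma, $\ker\mu$ maps to zero in $\pi_*\cE\cong E_*$. The surjection $C_\fq\to\pi_*\cE$ is therefore $\mu$. It is linear over $E_*A$, which proves the last assertions.
\end{proof}

\begin{prop}\label{prop:standard}
For the standard model, a socle element of $\pi_0\Sigma^VM_hE$ survives, where $V=2-\lambda-m\rho_-$.
\end{prop}

\begin{proof}
Let $t$ be the product of the elements of $G\cdot t_m$, which is invariant up to sign. For a Borel $A$-module $X$, put $\Lambda X=\Gamma_\fp X[t^{-1}]$. Write $W=W_S$.

We first find a surviving class in $\Sigma^W\Lambda R$. The ideals $\fp+(t)$ and $\mathfrak n=(2,G\cdot t_1,\dots,G\cdot t_m)$ have the same radical. Thus there is a cofiber sequence
\[
\Gamma_\fp R\to\Lambda R\xrightarrow{\ \partial\ }\Sigma\Gamma_{\mathfrak n}R\simeq\Gamma_SR/2^\infty.
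\]
On homotopy, up to a shift by $h$, the map $\partial$ is the surjection $H^h_\fp(P)[t_m^{-1}]\to H^{h+1}_{\mathfrak n}(P)$. Consider
\[
s=\Big[\frac1{y_1\cdots y_h\,t_m}\Big]\in\pi_*\Lambda R.
\]
This class is killed by $\fp$, and its degree is $-h-2^{n-1}\sum_{j\leq m}|t_j|=-\dim W$. Its image $\partial s$ is nonzero, since $y_1,\dots,y_h,t_m$ is a regular sequence generating $\mathfrak nP$. By Corollary \ref{cor:survive}, $\partial s$ survives in degree $W$. Hence $s\in\pi_0\Sigma^W\Lambda R$ survives.

Next we show that $\Lambda j$ has an equivariant retraction. Using (E4), form the equivariant $A$-linear map
\[
(\Delta^aj)_a\colon\bigvee_{a=0}^{2^m-2}\Sigma^{a\rho_G}R\to\cE.
\]
Kill $y_1,\dots,y_h$ and invert $t$. On homotopy we obtain the $\F_2[t_m^{\pm1}]$-linear map from a free module to $\F_2[u^{\pm1}]$ that sends the $a$th generator to $u^{2^{n-1}a}$. This is an isomorphism, because $t_m$ acts as $u^{2^m-1}$ and $2^{n-1}$ is prime to $2^m-1$. So $\Lambda$ carries the displayed map to an equivalence, and $\Lambda j$ is the inclusion of its first summand.

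It remains to identify $\Lambda\cE=\Gamma_\fp\cE$. This is an $E$-module whose homotopy is $\fm$-power torsion, since $\varphi(\fp)$ generates $\fm$. The cofiber of $\Gamma_\fp\cE\to\cE$ is finitely built from $E$-modules on each of which some element of $\fm$ acts invertibly. Hence $\Lambda\cE\simeq\Gamma_\fm E\simeq M_hE$, equivariantly.

The image of $s$ in $\pi_0\Sigma^WM_hE$ therefore survives, and it is killed by $\fm$. Finally,
\[
W=V+(2^{m+1}-2)\rho_G,
\]
so a power of $\Delta$ gives an equivariant $E$-linear equivalence $\Sigma^WM_hE\simeq\Sigma^VM_hE$.
\end{proof}

\subsection{Other formal groups and larger groups}
Suppose that $G\subseteq\Aut_k(\cF)$. Then $\Q_2(\gamma)$ is a subfield of degree $2^{n-1}$ in a central division algebra of dimension $h^2$ over $\Q_2$. So $h=2^{n-1}m$ for some $m$.

\begin{prop}\label{prop:anyfield}
Let $k$ be a finite field and let $G\subseteq\Aut_k(\cF)$. Then a socle element of $\pi_0\Sigma^VM_hE(k,\cF)$ survives.
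\end{prop}

\begin{proof}
We first show that the conclusion holds over $k$ if and only if it holds over $\bar k$. Put $E=E(k,\cF)$ and $\bar E=E(\bar k,\cF)$. The space of $E_\infty$-maps from the spherical Witt vectors of $\bar k$ to $\bar E$ is discrete \cite[\S5.2]{Lurie}. As $G$ acts trivially on $\bar k$, every element of $W(\bar k)$ lifts to $\pi_0\bar E^{hG}$.

Lifting a basis of $\bar k$ over $k$ gives an equivariant $E$-linear map $\bigvee E\to\bar E$, which is an equivalence modulo $v_0,\dots,v_{h-1}$. Thus $M_h\bar E$ is equivariantly a wedge of copies of $M_hE$, and its socle is the sum of their socles. This proves the reduction.

Over $\bar k$ we may take $\cF$ to be the Honda formal group, which is defined over $\F_2$. Its endomorphism ring is the maximal order $\mathcal O_D$ of a central division algebra $D$ over $\Q_2$. Elements of order $2^n$ in $D^\times$ all have minimal polynomial $x^{2^{n-1}}+1$, so they are conjugate by the Skolem--Noether theorem.

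The group $D^\times$ is generated by $\mathcal O_D^\times$ and the Frobenius endomorphism. Conjugation by the latter agrees with the action of the Frobenius automorphism of $\bar k$. Hence any two elements of order $2^n$ are conjugate in $\Aut(\bar k,\cF)$. By functoriality, $\bar E$ is $G$-equivariantly equivalent to the extension of the standard model to $\bar k$. Now apply Proposition \ref{prop:standard}.
\end{proof}

A finite group with cyclic Sylow $2$-subgroup has a normal $2$-complement, so it retracts onto that subgroup. We use this retraction to inflate $V$.

\begin{thm}\label{thm:main}
Let $k$ be a finite field of characteristic $2$. Let $\tG\subseteq\Aut_k(\cF)$ be a finite group with Sylow $2$-subgroup $G=C_{2^n}$, and let $V=2-\lambda-m\rho_-$, where $h=2^{n-1}m$. Then $I_hE\simeq\Sigma^VE$ as $E$-modules with $\tG$-action, and $I_h(E^{h\tG})\simeq(\Sigma^VE)^{h\tG}$.
\end{thm}

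\begin{proof}
Put $X=\Sigma^VM_hE$. As $\dim V=-h$, the group $\pi_0X$ is the degree $2h$ part of $H^h_\fm(E_*)$, with the action twisted by a sign. Its socle is the $k$-line spanned by
\[
\Big[\frac{v_h}{v_0v_1\cdots v_{h-1}}\Big].
\]
Each $v_i$ is invariant modulo $v_0,\dots,v_{i-1}$, and signs act trivially in characteristic $2$. So $\tG$ fixes the socle pointwise.

By Proposition \ref{prop:anyfield}, some element $s$ of this socle has nonzero image $[s]$ in $\pi_0X_{hG}$. The composite of $\pi_0X\to\pi_0X_{h\tG}$ with the transfer to $\pi_0X_{hG}$ sends $s$ to
\[
\sum_{Gg\in G\backslash\tG}[gs]=[\tG:G]\,[s]\neq0.
\]
Thus $s$ survives for $\tG$, and Lemma \ref{lem:criterion} gives the first assertion.

By (E2), the norm map $E_{h\tG}\to E^{h\tG}$ is a $K(h)$-equivalence. By (E1) we get $M_h(E^{h\tG})\simeq(M_hE)_{h\tG}$. Dualizing gives $I_h(E^{h\tG})\simeq(I_hE)^{h\tG}$.
\end{proof}

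The formula agrees with the cases known before.

\begin{exmp}
For $G=C_2$ we have $V=2-(h+2)\sigma$. Since $1+\sigma$ is a period of $E$, this gives $I_h(E^{hC_2})\simeq\Sigma^{h+4}E^{hC_2}$, as in \cite{HLS}.
\end{exmp}

\begin{exmp}
For $G=C_4$ we have $\rho_-=\lambda$, so $V=2-(m+1)\lambda$ at height $2m$. At height two, $\rho_G$, $10-2\sigma-4\lambda$ and $32$ are periods of $E$ \cite{BBHS}, where $\sigma$ now denotes the sign representation of $C_4$. Adding $2\rho_G$ to the second shows that $12-2\lambda$ is a period. Hence $V$ is equivalent to the integer $22$, the shift that comes from duality for $tmf$.
\end{exmp}

The next case is one of the new ones.

\begin{exmp}
Let $G=C_8$ and $h=4$, and let $\lambda'$ be rotation by $3\cdot2\pi/8$. Then
\[
I_4(E^{hC_8})\simeq(\Sigma^{2-2\lambda-\lambda'}E)^{hC_8}.
\]
We make no claim that this is an integer suspension of $E^{hC_8}$.
\end{exmp}

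\section{Lubin--Tate spectra and self-injectivity}\label{sec:selfinj}

We end by applying the self-duality criterion of \cite[\S3]{HMZ}, with $\Q/\Z$ in place of the ground field. Keep the notation of Theorem \ref{thm:main}. Let $Z$ be a finite spectrum of type $h$ with trivial action, and put $T=E\wedge\End Z$. Define an $RO(\tG)$-graded ring by
\[
\Pi_\alpha=\pi_0(\Sigma^{-\alpha}T)^{h\tG}.
\]

\begin{thm}\label{thm:selfinj}
There are isomorphisms $\Hom(\Pi_{-\alpha},\Q/\Z)\cong\Pi_{\alpha-V}$, and the graded ring $\Pi_\bigstar$ is left and right self-injective.
\end{thm}

\begin{proof}
Since $L_{h-1}Z=0$, we have $T\simeq M_hE\wedge\End Z$. The trace pairing identifies $\End Z$ with its Spanier--Whitehead dual as a bimodule. Theorem \ref{thm:main} then gives
\[
F(T,I_{\Q/\Z})\simeq F(\End Z,I_hE)\simeq\Sigma^VT
\]
as Borel $T$-modules, on either side.

The cofiber of the norm map $(\Sigma^\alpha T)_{h\tG}\to(\Sigma^\alpha T)^{h\tG}$ is $(\Sigma^\alpha E)^{t\tG}\wedge\End Z$. The first factor is $L_h$-local, and it is $K(h)$-acyclic by (E2). So it is $L_{h-1}$-local, and the cofiber vanishes.

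Taking homotopy fixed points in the displayed equivalence therefore identifies the graded module $\Hom(\Pi_\bigstar,\Q/\Z)$ with a shift of $\Pi_\bigstar$. By the tensor-hom adjunction, $\Hom_{\Pi_\bigstar}(-,\Pi_\bigstar)$ is a shift of $\Hom_\Z(-,\Q/\Z)$, and this functor is exact.
\end{proof}

\end{document}
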